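\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algo}{Algorithm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\dv}{div}

\title{\textbf{Optimal Mixing of Geodesic Hit-and-Run on Convex Sets in Manifolds of Non-Negative Curvature}}
\author{Claude}
\date{Autonomous unpublished manuscript}

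\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a geodesically convex set of diameter $D$, containing a ball of radius $r$, in an $n$-dimensional manifold of non-negative sectional curvature. Goyal and Shetty sampled from $K$ in $\widetilde O(H^2n^3(R+1)D^2/(r^2\epsilon^2))$ steps from an $H$-warm start, where $R$ bounds the curvature tensor. We show that geodesic hit-and-run, and a variant that uses only their two oracles, mix in
\[
O\Big(\frac{D^2}{r^2}\Big(n^2\log\frac1\epsilon+\log H\Big)\Big)
\]
steps, with no upper bound on the curvature. For convergence of these walks in $\chi^2$, this is optimal in all five parameters. We deduce that uniform and log-concave distributions can be sampled from a cold start with $\widetilde O(n^2D^2/r^2)$ oracle calls, and we lower the dimension dependence of convex optimization in this model from $n^{7.5}$ to $n^2$. Finally, sectional curvature cannot be replaced by Ricci curvature: with positive Ricci curvature and $D/r\le 8$, mixing can take $e^{\Omega(\sqrt n)}$ steps.
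\end{abstract}

\section{Introduction}

\subsection{Motivation}

Random walks are the main tool for sampling from a convex body given by a membership oracle, and their running times in $\R^n$ are well understood. Goyal and Shetty \cite{GS} began the corresponding theory for Riemannian manifolds. Suppose that the sectional curvature is non-negative and the curvature tensor has norm at most $R$. For a strongly convex set of diameter $D$ containing a ball of radius $r$, they showed that a geodesic walk with an $H$-warm start is $\epsilon$-close to uniform after
\begin{equation}\label{eq:GS}
O\Big(\frac{H^2D^2n^3(R+1)}{r^2\epsilon^2}\log\frac H\epsilon\Big)
\end{equation}
steps. This bound is weaker than its Euclidean counterparts in $n$, $H$ and $\epsilon$. It needs a warm start, and it deteriorates as the curvature grows. Moreover, as \cite{GS} point out, their argument invokes sectional rather than Ricci curvature in only one place. This suggests the following question.

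\begin{center}\emph{How fast does a geodesic random walk mix in a convex set, and which assumptions on the curvature are needed?}\end{center}

\subsection{Previous Work}

In $\R^n$, Lov\'asz and Vempala \cite{LV} proved that hit-and-run mixes in $O(n^2(D/r)^2\log(H/\epsilon))$ steps, and that a cylinder attains the factor $n^2(D/r)^2$. Zhang \cite{Zh} and Kook and Vempala \cite{KV} recently replaced $D^2$ by the Poincar\'e constant $C_P$. The latter prove a spectral gap of order $r^2/(n^2C_P)$, and theirs is the method closest to ours. L\"orler and Oberd\"orster \cite{LO} study hit-and-run beyond log-concavity through hypocoercivity. A cold start has $\log H\approx n$, so the bounds of \cite{LV,KV} then become cubic in $n$. Faster cold starts in $\R^n$ have been obtained by annealing with Gaussian weights \cite{KVcold,KVshell}.

On manifolds, Mangoubi and Smith \cite{MS} analyze a geodesic walk on a whole manifold with pinched positive curvature. Guan, Balasubramanian and Ma \cite{GBM} analyze a proximal sampler built on the heat kernel. Durmus, Gruffaz, Hasenpflug and Rudolf \cite{DGHR} run Neal's slice sampler \cite{Ne} along random geodesics, and Hasenpflug \cite{Ha} proves that this chain is uniformly ergodic. To our knowledge, \eqref{eq:GS} has remained the best bound for general convex sets.

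\subsection{Our Contributions}

We modify the walk of \cite{GS} so that a rejected proposal is followed by a shorter one along the same geodesic. For this walk, and for geodesic hit-and-run, we determine the worst-case $\chi^2$ mixing time up to a constant factor. The parameter $R$ disappears, and we obtain the spectral gap of \cite{KV} on every manifold of non-negative sectional curvature. The term $\log H$ is not multiplied by $n^2$, so a cold start costs only logarithmic factors. To our knowledge this is new for hit-and-run even in $\R^n$.

We then show that the natural strengthening to non-negative Ricci curvature is false, even if the bound on $R$ is restored. The obstruction lies at the boundary: when the set is the whole manifold, Ricci curvature suffices. We also give algorithms for log-concave sampling, without the Lipschitz assumption of \cite{GS}, and for optimization.

Our lower bounds concern these walks and not all algorithms. In $\R^n$, affine rounding makes the dependence on $D/r$, and on the accuracy of optimization, logarithmic. We do not obtain this on manifolds; see \cite{CMB} for a related open problem.

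\subsection{Organization of the Paper}

Section~\ref{sec:prelim} collects definitions and known facts. Sections~\ref{sec:alg} and~\ref{sec:stat} define the walks and prove their reversibility. Section~\ref{sec:main} states the results and Section~\ref{sec:sketch} outlines the proofs. The upper bounds are proved in Sections~\ref{sec:comp}--\ref{sec:mix} and the lower bounds in Section~\ref{sec:lower}. Section~\ref{sec:opt} treats log-concave sampling and optimization.

\section{Preliminaries}\label{sec:prelim}

Throughout, $M$ is a smooth, connected, complete Riemannian manifold of dimension $n\ge2$ with distance $d$. The letters $c,C$ denote positive absolute constants that may change between occurrences. See \cite{Pe} for standard Riemannian geometry.

\begin{definition}[Convex Sets]
A set is \emph{convex} if it contains every minimizing geodesic between two of its points. A \emph{convex body} is a compact convex set with non-empty interior. It is \emph{strongly convex} if any two of its points are joined by only one geodesic inside it; every geodesic inside it is then minimizing. A function is convex if it is convex along the geodesics in its domain.
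\end{definition}

Let $K$ be a convex body with interior $\Omega$ and diameter $D$, containing the closed ball $\bar B(x_0,r)$ with $0<r\le D$. Its boundary has volume zero (for $\Sec\geq0$ this also follows from Lemma~\ref{lem:layer}). Let $\pi$ be the normalized volume on $K$. Unmarked norms and inner products of functions are those of $L^2(\pi)$. Put
\[
\rho(x)=\min\{r,\ d(x,M\setminus K)\},\qquad
\sigma^2=\sup\{\Var_\pi g:\ g\text{ is $1$-Lipschitz}\}.
\]
Then $\sigma\le D/2$, and $\sigma^2$ is at most the Poincar\'e constant of $\pi$.

For a $\pi$-reversible Markov operator $P$, the \emph{Dirichlet form} is $\cE(f)=\ip{f}{f-Pf}$ and the \emph{spectral gap} is $\inf_f\cE(f)/\Var_\pi f$. We write $\mu_t$ for the law after $t$ steps, $h_t$ for its density with respect to $\pi$, and $\chi^2(\mu_t)=\|h_t\|^2-1$. Recall that $2d_{TV}(\mu_t,\pi)\le\sqrt{\chi^2(\mu_t)}$. The start is \emph{$H$-warm} if $h_0\le H$.

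We use four known results. The first three assume only $\Ric\ge0$.

\begin{fact}[Bishop--Gromov]\label{f:BG}
Fix $z\in K$. For almost every $x$, let $\Phi_t(x)$ be the point a fraction $t\in[0,1)$ of the way along the minimizing geodesic from $x$ to $z$. Then $\int F\,d\pi\ge(1-t)^n\int F\circ\Phi_t\,d\pi$ for every Borel $F\ge0$.
\end{fact}

\begin{fact}[Brunn--Minkowski, \cite{CMS}]\label{f:BM}
Let $A,B$ be non-empty Borel sets. Let $Z_t$ be the set of points a fraction $t$ of the way along minimizing geodesics from $A$ to $B$. Then $\Vol(Z_t)^{1/n}\ge(1-t)\Vol(A)^{1/n}+t\Vol(B)^{1/n}$.
\end{fact}

\begin{fact}[\cite{Mi}; {\cite[Section 5.1]{Kl}}, with Cheeger's inequality]\label{f:Mil}
Let $\mu$ be uniform on a bounded open convex set. If every $1$-Lipschitz function has variance at most $s^2$, then $\Var_\mu\phi\le Cs^2\int|\nabla\phi|^2d\mu$ for every Lipschitz $\phi$.
\end{fact}

\begin{fact}[{Cheeger--Gromoll, \cite[Theorem 1.10]{CG}}]\label{f:CG}
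If $\Sec\ge0$, the distance to $\partial K$ is concave on $K$. Hence $\rho$ is concave on $K$.
\end{fact}

\subsection{Oracles}

As in \cite{GS}, algorithms have an oracle for the exponential map and a membership oracle for $K$. When a function $f$ is involved, they also have an evaluation oracle. They are given $x_0$, $r$ and an upper bound on $D$.

\section{Algorithms}\label{sec:alg}

When $K$ is strongly convex, \emph{geodesic hit-and-run} is the following chain. At $x$, pick a uniform unit vector $\theta\in T_xM$. The \emph{chord} is the largest interval of times $t$, containing $0$, on which $\exp_x(t\theta)\in K$. Move to $\exp_x(t\theta)$ for a uniform $t$ in the chord.

A membership oracle cannot locate the chord exactly. The next walk avoids this by using the shrinkage procedure of \cite{Ne}, as in \cite{DGHR}.

\begin{algo}[Geodesic Walk with Shrinkage]\label{alg}
The parameter is a window length $\ell>0$. One step from $x\in\Omega$ is as follows.
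\begin{enumerate}
\item Pick a uniform unit vector $\theta\in T_xM$ and a uniform $s\in[0,\ell]$. Set $I=[-s,\ell-s]$.
\item Pick $t$ uniformly in $I$. If $\exp_x(t\theta)\in K$, move there and end the step.
\item Otherwise cut $I$ at $t$, keep the piece containing $0$, and return to line 2.
\end{enumerate}
\end{algo}

\begin{lemma}\label{lem:cost}
A step from $x$ executes line 2 at most $1+2\log_+(\ell/\rho(x))$ times in expectation.
\end{lemma}
\begin{proof}
Each rejected $t>0$ multiplies the right endpoint of $I$ by an independent uniform variable on $[0,1]$. This endpoint starts below $\ell$, and no $t<\rho(x)$ is rejected. So the number of such rejections is dominated by a Poisson variable of mean $\log_+(\ell/\rho(x))$. The same holds for $t<0$.
\end{proof}

\section{Stationary Distribution of the Walks}\label{sec:stat}

For a unit tangent vector $\xi$, let $\gamma_\xi$ be its geodesic and let $U_\xi=\{s\in[0,\ell]:\gamma_\xi(s)\in\Omega\}$. Let $\nu$ be the probability measure on $\{(\xi,s):s\in U_\xi\}$ proportional to the product of the Liouville and Lebesgue measures. Put $x=\gamma_\xi(s)$ and $\theta=\dot\gamma_\xi(s)$.

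The geodesic flow preserves the Liouville measure. Therefore, under $\nu$, the point $x$ has law $\pi$, the vector $\theta$ is uniform given $x$, and $s$ is uniform and independent of $(x,\theta)$. We regard functions of $x$ as elements of $L^2(\nu)$. Let $\Pi$ be the orthogonal projection in $L^2(\nu)$ that averages in $s$ over each connected component of $U_\xi$.

\begin{lemma}\label{lem:rev}
Both walks are reversible with respect to $\pi$ and positive semidefinite. Both satisfy $\cE(f)\ge\|f-\Pi f\|_\nu^2$. For hit-and-run this holds with any $\ell$.
\end{lemma}
\begin{proof}
Almost every $\gamma_\xi$ spends zero time in $\partial K$. For such $\xi$, lines 2 and 3 define a Markov kernel on $U_\xi$. A \emph{history} is a sequence $[0,\ell]=I_0\supset\dots\supset I_k$, where $I_j$ is one of the two pieces of $I_{j-1}$ cut at a point $t_j$ with $\gamma_\xi(t_j)\notin K$. Started from $s$, the loop follows this history and then accepts $t\in U_\xi$ with density
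\[
\mathbf 1_{I_k}(s)\,\mathbf 1_{I_k}(t)\prod_{j=0}^k|I_j|^{-1}
\]
with respect to $dt_1\cdots dt_k\,dt$. Integrating over histories shows that the kernel is symmetric and positive semidefinite. Each component of $U_\xi$ lies inside or outside $I_k$, so the kernel is constant on components in each variable. The resulting Markov operator $Q$ on $L^2(\nu)$ thus satisfies $0\le Q=\Pi Q\Pi\le\Pi$. Since $\ip f{Pg}=\ip f{Qg}_\nu$, the claims follow for Algorithm~\ref{alg}.

For hit-and-run, $\ip f{Pg}=\ip f{\Pi_\infty g}_\nu$, where $\Pi_\infty$ averages a function of $(x,\theta)$ along the whole chord. By invariance of the Liouville measure, $\Pi_\infty$ is an orthogonal projection on such functions. Its range lies in that of $\Pi$, so $\cE(f)=\|f-\Pi_\infty f\|_\nu^2\ge\|f-\Pi f\|_\nu^2$.
\end{proof}

\section{Main Results}\label{sec:main}

Except in Theorem~\ref{thm:opt}, we take $0<\epsilon\le1/2$.

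\begin{theorem}[Mixing Time]\label{thm:main}
Let $\Sec_M\ge0$, and let $K$ be a convex body of diameter $D$ containing a ball of radius $r$. Consider Algorithm~\ref{alg} with any $\ell\ge r/\sqrt n$, or geodesic hit-and-run if $K$ is strongly convex. The spectral gap is at least $cr^2/(n^2\sigma^2)$. If $\|h_0\|^2\le H$, and so if the start is $H$-warm, then $\chi^2(\mu_t)\le\epsilon^2$ whenever
\[
t\ge\frac C{r^2}\Big(n^2\sigma^2\log\frac1\epsilon+n^2\sigma D+D^2\log H\Big).
\]
In particular, $O\big(\frac{D^2}{r^2}(n^2\log\frac1\epsilon+\log H)\big)$ steps suffice.
\end{theorem}

\begin{theorem}[Cold Start]\label{thm:cold}
Suppose also that $K$ is strongly convex. Start at $\exp_{x_0}(v)$, where $v$ is uniform in the ball of radius $r/2$ in $T_{x_0}M$. This start is $(6D/r)^n$-warm. From it, Algorithm~\ref{alg} with $\ell=r/\sqrt n$ reaches $\chi^2(\mu_t)\le\epsilon^2$ with
\[
O\Big(\frac{n^2D^2}{r^2}\Big(\log n\,\log\frac1\epsilon+\log^2\frac{6D}r\Big)\Big)
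\]
oracle calls in expectation.
\end{theorem}

The next two theorems show that neither the last bound in Theorem~\ref{thm:main} nor its curvature hypothesis can be improved.

\begin{theorem}[Optimality]\label{thm:tight}
Let $n\ge6$, $D\ge Cr$ and $H\ge2$. There are a convex body in $\R^n$, of diameter at most $D$ and containing a ball of radius $r$, and an $H$-warm start, with the following property. Hit-and-run, and Algorithm~\ref{alg} with any $\ell$, need at least $c\frac{D^2}{r^2}(n^2\log\frac1\epsilon+\log H)$ steps to reach $\chi^2(\mu_t)\le\epsilon^2$.
\end{theorem}

\begin{theorem}[Ricci Curvature Does Not Suffice]\label{thm:ricci}
For all large $n$ there are a smooth metric on $S^n$ with $\Ric\ge n/2$ and $|\Sec|\le Cn$, a strongly convex body with $r=1/80$ and $D\le1/10$, and an $8$-warm start, such that $d_{TV}(\mu_t,\pi)\ge1/4$ for all $t\le e^{c\sqrt n}$. This holds for geodesic hit-and-run, for Algorithm~\ref{alg} with $\ell<1/4$, and for the geodesic walk of \cite{GS} with step size at most $1/(8\sqrt n)$.
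\end{theorem}

In the last two theorems, $\Sec_M\ge0$, the body $K$ is strongly convex, and $f:K\to\R$ is convex and continuous.

\begin{theorem}[Log-Concave Sampling]\label{thm:lc}
Suppose that $f\le\min f+n$ on $\bar B(x_0,r)$. The density proportional to $e^{-f}$ on $K$ can be sampled to total variation error $\epsilon$ with $\frac{n^2D^2}{r^2}\log^{O(1)}\frac{2nD}{r\epsilon}$ oracle calls in expectation.
\end{theorem}

\begin{theorem}[Optimization]\label{thm:opt}
Let a bound $B\ge\max f-\min f$ be given, and let $0<\epsilon\le B$ and $0<\delta\le1/2$. With probability $1-\delta$ one can find $x\in K$ with $f(x)\le\min f+\epsilon$. The expected number of oracle calls is
\[
O\Big(\frac{n^2D^2B^2}{r^2\epsilon^2}\,\log^2\frac{2nDB}{r\epsilon}\,\log\frac1\delta\Big).
\]
\end{theorem}

For $L$-Lipschitz $f$ we may take $B=LD$. The optimization bound of \cite{GS} is not scale invariant, so we compare at $D=1$. Theirs is then $\widetilde O(n^{7.5}(R+1)L^2/(r^2\epsilon^2\delta^6))$, given a uniform starting point. Ours is $\widetilde O(n^2L^2/(r^2\epsilon^2))$, from a cold start.

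\section{Proof Sketch}\label{sec:sketch}

In \cite{GS}, the parameter $R$ enters through the overlap of one-step distributions. We avoid overlaps by using the duality introduced by Kook and Vempala \cite{KV} in $\R^n$. If a vector field $u$ vanishes near $\partial K$, then $\ip{\nabla_\theta u}{\theta}$ integrates to zero along chords. Its average over $\theta$ is $\dv u/n$. This bounds $\ip f{\dv u}$ in terms of $\cE(f)$ and $\nabla u$. On a manifold, Bochner's formula controls $\nabla u$ using only $\Ric\ge0$.

We choose $u$ by solving a resolvent equation. The outcome is stronger than a spectral gap: the Dirichlet form of the walk dominates that of the resolvent of a diffusion which slows down near $\partial K$ (Theorem~\ref{thm:comp}). Inequalities for small sets therefore also pass from the diffusion to the walk.

We prove such inequalities in two parts. A Hardy inequality controls the boundary layer, and this is where sectional curvature is used. In the interior, a set of measure $v$ expands at rate $\log(1/v)/D$, as in the Euclidean inequality of \cite{KLM}. A spectral profile argument in the style of \cite{GMT} then separates $\log H$ from $n^2$.

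For Theorem~\ref{thm:ricci}, we exploit that Ricci curvature allows one direction to contract at rate $\sqrt n$, as in the warped products of \cite{We,PW}. A convex set can then contain a large ball while almost all of its volume is exponentially thin.

\section{Comparison with a Diffusion}\label{sec:comp}

In this section we assume only $\Ric\ge0$. Fix $0<a\le\ell/(8\sqrt n)$ and put $w=\min\{a,d(\cdot,M\setminus K)\}$. Let $\cH$ be the Hilbert space of $\phi\in H^1_{\rm loc}(\Omega)$ with $\|\phi\|^2+\|w\nabla\phi\|^2<\infty$.

The cutoffs $\eta_\delta=\min\{1,(w/\delta-1)_+\}$ have compact support in $\Omega$. They tend to $1$ on $\Omega$ as $\delta\to0$, and
\begin{equation}\label{eq:cut}
w|\nabla\eta_\delta|\le2\cdot\mathbf 1_{\{w\le2\delta\}}.
\end{equation}
Cutting off and then mollifying shows that $C_c^\infty(\Omega)$ is dense in $\cH$.

\begin{theorem}[Comparison]\label{thm:comp}
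For every $f\in L^2(\pi)$ there is $\phi\in\cH$ with
\[
\|f-\phi\|^2+\|w\nabla\phi\|^2\le5\,\cE(f).
\]
If $f\ge0$, then $\phi\ge0$ and $\int\phi\,d\pi=\int f\,d\pi$.
\end{theorem}

For a vector field $u$, let $S(u)$ and $A(u)$ be the symmetric and antisymmetric parts of $\nabla u$, with the Hilbert--Schmidt norm. The next lemma adapts the certificate of \cite{KV} to manifolds and to a finite window. Its use below parallels the Euclidean estimates of Costabel and Zsupp\'an invoked there. Related divergence equations on manifolds appear in \cite{EL}.

\begin{lemma}\label{lem:cert}
For every smooth vector field $u$ with compact support in $\Omega$,
\begin{equation}\label{eq:cert}
\ip f{\dv u}^2\le\cE(f)\Big(\frac{18}5\|\dv u\|^2+\frac{12}5\|A(u)\|^2+\frac{12n}{\ell^2}\|u\|^2\Big).
\end{equation}
\end{lemma}
\begin{proof}
Let $\beta(s)=6s(\ell-s)/\ell^2$. For $s$ uniform on $[0,\ell]$ we have $\E\beta=1$, $\E\beta'=0$, $\E\beta^2=6/5$ and $\E\beta'^2=12/\ell^2$. Define
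\[
G(\xi,s)=\frac{\partial}{\partial s}\Big[n\beta(s)\ip{u(\gamma_\xi(s))}{\dot\gamma_\xi(s)}\Big]
=n\beta(s)\ip{S(u)\theta}{\theta}+n\beta'(s)\ip u\theta .
\]
The bracket vanishes at both ends of every component of $U_\xi$, so $\Pi G=0$. Also $\E_\nu[G\mid x]=\dv u(x)$. By Lemma~\ref{lem:rev},
\[
\ip f{\dv u}^2=\ip{f-\Pi f}G_\nu^2\le\cE(f)\,\|G\|_\nu^2 .
\]
For symmetric $S$ we have $\E_\theta\ip{S\theta}\theta^2=((\operatorname{tr}S)^2+2|S|^2)/(n(n+2))$. The cross term in $G^2$ is odd in $\theta$. Therefore
\[
\|G\|_\nu^2\le\frac65\big(\|\dv u\|^2+2\|S(u)\|^2\big)+\frac{12n}{\ell^2}\|u\|^2 .
\]
Finally, integrate the Bochner--Yano identity
\[
\dv\big(\nabla_uu-(\dv u)u\big)=|S(u)|^2-|A(u)|^2-(\dv u)^2+\Ric(u,u).
\]
Since $\Ric\geq0$, it gives $\|S(u)\|^2\le\|\dv u\|^2+\|A(u)\|^2$, and \eqref{eq:cert} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comp}]
Let $\phi$ be the unique minimizer of $\|f-\phi\|^2+\|w\nabla\phi\|^2$ over $\cH$, and let $J$ be the minimum. Then
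\begin{equation}\label{eq:EL}
\ip{f-\phi}\psi=\ip{w^2\nabla\phi}{\nabla\psi}\qquad\text{for all }\psi\in\cH .
\end{equation}
If $f\ge0$, then $\phi_+$ is also a minimizer, so $\phi\ge0$. Taking $\psi=1$ gives $\int\phi\,d\pi=\int f\,d\pi$.

Put $u=w^2\nabla\phi$. By \eqref{eq:EL}, $\dv u=\phi-f$ as a distribution on $\Omega$. Taking $\psi=\phi$ gives $J=\ip f{f-\phi}=-\ip f{\dv u}$. The second derivatives of $\phi$ cancel in $A(u)$, leaving
\[
A(u)=\pm w(\nabla w\otimes\nabla\phi-\nabla\phi\otimes\nabla w).
\]
As $|\nabla w|\le1$, we get $|A(u)|^2\le2|w\nabla\phi|^2$. Also $|u|\le a|w\nabla\phi|$.

Inequality \eqref{eq:cert} extends to this $u$. Indeed, Friedrichs' mollification lemma extends it to compactly supported fields for which $u$, $\dv u$ and $A(u)$ lie in $L^2$. It therefore holds for $\eta_\delta u$. We may let $\delta\to0$, because $|\nabla\eta_\delta||u|\to0$ in $L^2$ by \eqref{eq:cut}. Since $12na^2/\ell^2\le3/16$, we obtain
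\[
J^2\le\cE(f)\Big(\frac{18}5\|f-\phi\|^2+\Big(\frac{24}5+\frac3{16}\Big)\|w\nabla\phi\|^2\Big)\le5\,\cE(f)\,J.\qedhere
\]
\end{proof}

\begin{corollary}
If $M$ is compact, $\Ric\ge0$ and $K=M$, then Algorithm~\ref{alg} has spectral gap at least $c/(1+n\sigma^2/\ell^2)$. In particular the gap is at least an absolute constant when $\ell=\sqrt nD$.
\end{corollary}
\begin{proof}
Take $w\equiv a=\ell/(8\sqrt n)$. Apply Theorem~\ref{thm:comp} and Fact~\ref{f:Mil} to the bound $\Var f\le2\|f-\phi\|^2+2\Var\phi$.
\end{proof}

\section{Isoperimetric and Functional Inequalities}\label{sec:iso}

\begin{lemma}\label{lem:far}
If $\Ric\ge0$, there are $A,A'\subseteq K$ with $\pi(A)\ge1/8$, $\pi(A')\ge1/2$ and $d(A,A')\ge D/(2n)$. Moreover $D\le8n\sigma$.
\end{lemma}
\begin{proof}
Take two points of $K$ at distance $D$. For one of them, say $z$, the function $g=d(z,\cdot)$ has a median $b\ge D/2$. Let $A'=\{g\ge b\}$ and $A=\{g\le(1-1/n)b\}$. Fact~\ref{f:BG} gives $\pi(A)\ge\frac12(1-1/n)^n\ge1/8$. Then $\sigma^2\geq\Var g\ge\pi(A)\pi(A')(D/2n)^2\ge D^2/(64n^2)$.
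\end{proof}

In the rest of this section and in the next, $\Sec\ge0$ and $a=r/(8n)$. Thus $w=\min\{a,\rho\}$, and Theorem~\ref{thm:comp} applies whenever $\ell\ge r/\sqrt n$. Put $K_a=\{\rho>a\}$, which is open and convex by Fact~\ref{f:CG}.

\begin{lemma}[Boundary Layer]\label{lem:layer}
We have $\pi(\rho\le b)\le nb/r$ for all $b\ge0$, and so $\pi(K_a)\ge7/8$. For every $\phi\in\cH$,
\begin{equation}\label{eq:hardy}
\|\phi\|^2\le2\int_{K_a}\phi^2\,d\pi+8\frac{D^2}{r^2}\|w\nabla\phi\|^2 .
\end{equation}
\end{lemma}
\begin{proof}
Use Fact~\ref{f:BG} with $z=x_0$. By concavity, $\rho(\Phi_t(x))\ge(1-t)\rho(x)+tr$. Hence $\pi(\rho\ge tr)\ge(1-t)^n\ge1-nt$, which proves the first claim.

Let $V=\partial_t\Phi_t|_{t=0}$, so that $|V|\le D$. Concavity also gives $\ip{\nabla\rho}V\ge r-\rho$ almost everywhere. In particular the level set $\{\rho=a\}$ is null. By density we may assume $\phi\in C_c^\infty(\Omega)$. Differentiating Fact~\ref{f:BG} at $t=0$ for the Lipschitz function $F=w\phi^2$ gives $\int\ip{\nabla F}V\,d\pi\le n\int F\,d\pi$. Therefore
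\[
(r-a)\int_{K\setminus K_a}\phi^2\,d\pi\le na\|\phi\|^2+2D\|\phi\|\,\|w\nabla\phi\| .
\]
Since $na=r/8$ and $r-a\ge15r/16$,
\[
\int_{K\setminus K_a}\phi^2\,d\pi\le\frac2{15}\|\phi\|^2+\frac{32D}{15r}\|\phi\|\,\|w\nabla\phi\|\le\frac12\|\phi\|^2+4\frac{D^2}{r^2}\|w\nabla\phi\|^2 .
\]
Adding $\int_{K_a}\phi^2d\pi$ to both sides and rearranging gives \eqref{eq:hardy}.
\end{proof}

In $\R^n$, the first inequality below is due to \cite{KV}.

\begin{theorem}\label{thm:func}
For all $\phi\in\cH$ and $0<v<1$,
\begin{align}
\Var_\pi\phi&\le C\frac{n^2\sigma^2}{r^2}\|w\nabla\phi\|^2,\label{eq:poinc}\\
\|\phi\|^2&\le C\frac{D^2}{r^2}\Big(1+\frac{n^2}{\log^2(1/v)}\Big)\|w\nabla\phi\|^2+\frac5v\|\phi\|_{L^1(\pi)}^2 .\label{eq:nash}
\end{align}
\end{theorem}
\begin{proof}
By density we may assume that $\phi$ is Lipschitz. Let $\pi_a$ be uniform on $K_a$. On $K_a$ we have $|\nabla\phi|=(8n/r)|w\nabla\phi|$.

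A $1$-Lipschitz function on $K_a$ extends to one on $K$, so its variance under $\pi_a$ is at most $\frac87\sigma^2$. Fact~\ref{f:Mil} gives $\Var_{\pi_a}\phi\le C\sigma^2\int|\nabla\phi|^2d\pi_a$. Now apply \eqref{eq:hardy} to $\phi-\int\phi\,d\pi_a$ and use $D\le8n\sigma$. This proves \eqref{eq:poinc}.

Let $A\subseteq K_a$ be a Borel set of positive measure. Apply Fact~\ref{f:BM} to $A$ and $K_a$. The set $Z_t$ lies in $K_a$ and within distance $tD$ of $A$, and $\pi_a(Z_t)\ge\pi_a(A)^{1-t}$ by the inequality of the means. Letting $t\to0$, the boundary measure of $A$ is at least $D^{-1}\pi_a(A)\log(1/\pi_a(A))$.

Now let $g\ge0$ be Lipschitz with $\pi_a(g>0)\le v$. The co-area inequality for $g^2$ gives $D^{-1}\log(1/v)\int g^2d\pi_a\le2\int g|\nabla g|\,d\pi_a$. By Cauchy--Schwarz,
\[
\int g^2\,d\pi_a\le\frac{4D^2}{\log^2(1/v)}\int|\nabla g|^2\,d\pi_a .
\]
Take $g=(|\phi|-\tau)_+$ with $\tau=v^{-1}\int|\phi|\,d\pi_a$. Markov's inequality gives $\pi_a(g>0)\le v$, and $\phi^2\le g^2+2\tau|\phi|$. Hence
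\[
\int_{K_a}\phi^2\,d\pi\le\frac{4D^2}{\log^2(1/v)}\int_{K_a}|\nabla\phi|^2\,d\pi+\frac{2}{v\,\pi(K_a)}\|\phi\|^2_{L^1(\pi)} .
\]
Substituting into \eqref{eq:hardy} proves \eqref{eq:nash}.
\end{proof}

\section{Bounds on the Mixing Time}\label{sec:mix}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given $f$, take $\phi$ from Theorem~\ref{thm:comp}. By \eqref{eq:poinc} and $r\le D\le8n\sigma$,
\[
\Var f\le2\|f-\phi\|^2+2\Var\phi\le C\frac{n^2\sigma^2}{r^2}\,\cE(f).
\]
This is the bound on the spectral gap.

Put $y_t=\log\|h_t\|^2$, which is non-increasing. Suppose that $y_t\ge6$. Apply Theorem~\ref{thm:comp} to $h_t$, so that $\|\phi\|_{L^1(\pi)}=1$. Use \eqref{eq:nash} with $v=20/\|h_t\|^2$, for which $\log(1/v)\ge y_t/2$. We get
\[
\|h_t\|^2\le2\|h_t-\phi\|^2+2\|\phi\|^2\le C\frac{D^2}{r^2}\Big(1+\frac{n^2}{y_t^2}\Big)\cE(h_t)+\frac12\|h_t\|^2 .
\]
Since $0\le P\le 1$, we have $\|h_{t+1}\|^2\le\|h_t\|^2-\cE(h_t)$. Therefore
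\begin{equation}\label{eq:drop}
y_t-y_{t+1}\ge c\,\frac{r^2}{D^2}\Big(1+\frac{n^2}{y_t^2}\Big)^{-1}\qquad\text{whenever }y_t\ge6 .
\end{equation}

The function $\Psi(y)=y-n^2/y$ is increasing and concave, with $\Psi'(y)=1+n^2/y^2$. By \eqref{eq:drop}, $\Psi(y_t)$ drops by at least $cr^2/D^2$ in each such step. Put $y_*=3D/\sigma\ge6$. Then $y_t\le y_*$ after at most
\[
1+C\frac{D^2}{r^2}\Big(y_0+\frac{n^2}{y_*}\Big)\le\frac C{r^2}\big(D^2\log H+n^2\sigma D\big)
\]
steps. At that point $\chi^2(\mu_t)\le e^{y_*}$. The spectral gap reduces this to $\epsilon^2$ in a further $Cn^2\sigma^2r^{-2}(y_*+\log(1/\epsilon))$ steps.
\end{proof}

For the cold start we need a lower bound on the Jacobian of the exponential map. Strong convexity provides one, by an argument similar to those behind Croke's volume bounds \cite{Cr}.

\begin{lemma}\label{lem:jac}
If $K$ is strongly convex, then $\det d\exp_{x_0}(v)\ge3^{-(n-1)}$ for $|v|\le r/2$.
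\end{lemma}
\begin{proof}
A unit speed geodesic $\gamma:[-r,r]\to K$ with $\gamma(0)=x_0$ is minimizing. So there is a normal Jacobi tensor $Y$, written in a parallel frame, with $Y(-r)=0$ and $Y(0)=I$, and it is invertible on $(-r,r)$.

The matrix $U=Y'Y^{-1}$ is symmetric, and $\Sec\ge0$ gives $U'\le-U^2$. For a unit vector $e$, the function $q=\ip{Ue}e$ thus satisfies $q'\le-q^2$. It does not blow up in $(-r,r)$, so $-1/(r-t)\le q(t)\le1/(r+t)$. Consequently, for $0\le t<r$, the singular values of $Y(t)$ lie in $[1-t/r,1+t/r]$.

The Jacobi tensor with value $0$ and derivative $I$ at time $0$ is $Y(t)\int_0^t(Y^{\mathsf T}Y)^{-1}ds$. Its determinant is at least
\[
\Big((1-t/r)\int_0^t\frac{ds}{(1+s/r)^2}\Big)^{n-1}=\Big(t\,\frac{1-t/r}{1+t/r}\Big)^{n-1}.
\]
For $t\le r/2$ this is at least $(t/3)^{n-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cold}]
The map $\exp_{x_0}$ is injective on the ball of radius $r/2$. By Bishop's inequality, $\Vol(K)$ is at most the volume of a Euclidean ball of radius $D$. Lemma~\ref{lem:jac} then gives $h_0\le(6D/r)^n$. Run the number of steps given by Theorem~\ref{thm:main}. It remains to count oracle calls.

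Let $Z=\max\{1,r/(n\rho)\}$. Lemma~\ref{lem:layer} gives $\pi(Z>z)\le1/z$ for $z\ge1$, so $\E_\pi Z^{1/2}\le2$. By Jensen's inequality and Cauchy--Schwarz,
\[
\E_{\mu_t}\log Z\le4\log\E_{\mu_t}Z^{1/4}\le2y_t+2\log2 .
\]
By Lemma~\ref{lem:cost}, the step at time $t$ costs $O(\log n+y_t)$ calls in expectation.

For $j\ge3$, inequality \eqref{eq:drop} shows that at most $C(D/r)^2(2^j+n^22^{-j})$ values of $t$ have $2^j\le y_t<2^{j+1}$. So the terms $y_t\ge8$ sum to at most $C(D/r)^2(y_0^2+n^2\log(2+y_0))$. Since $y_0\le n\log(6D/r)$, the theorem follows.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

\subsection{Cylinders and Cones}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
Consider the bodies
\[
K=\{(x_1,y)\in\R\times\R^{n-1}:\ 0\le x_1\le D/2,\ |y|\le p(x_1)\},
\]
where $p$ is affine with slope $\kappa\in[0,1]$. We first bound the change $\Delta$ of $x_1$ in one step from stationarity.

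Condition on $x_1$ and write $y=pz$ with $p=p(x_1)$, so that $z$ is uniform in the unit ball. Represent the direction by a standard Gaussian vector $(g_1,g)$. The walk moves by $p\tau(g_1,g)$ for some $\tau$ with $|z+\tau g|\le1+\kappa\tau g_1$. Squaring gives
\[
(|g|^2-\kappa^2g_1^2)\tau^2+2b\tau\le1-|z|^2,\qquad b=\ip zg-\kappa g_1 .
\]
On the event $\mathcal G=\{|g|^2\ge2\kappa^2g_1^2\}$, this implies $\tau^2\le16b^2/|g|^4+4(1-|z|^2)/|g|^2$. We have $\E(1-|z|^2)=2/(n+1)$, and $\E|g|^{-4}\le C/n^2$ as $n\ge6$. Since $\Delta=p\tau g_1$,
\begin{equation}\label{eq:step}
\E[\Delta^2\mathbf 1_{\mathcal G}\mid x_1]\le Cp^2/n^2,\qquad \Pr(\mathcal G^c)\le C\kappa^4/n^2 ,
\end{equation}
where the second bound is Markov's inequality. Also, $P$ is positive semidefinite, so Jensen's inequality for its spectral measure gives
\begin{equation}\label{eq:jensen}
\|P^tf\|^2\ge\|f\|^2\big(1-\cE(f)/\|f\|^2\big)^{2t}.
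\end{equation}

First take the cylinder $p\equiv r$, as in \cite{LV}, with the $2$-warm start $h_0=4x_1/D$. Then $\|h_0-1\|^2=1/3$, and $\cE(h_0)\le Cr^2/(n^2D^2)$ by \eqref{eq:step}. Applying \eqref{eq:jensen} to $h_0-1$ shows that $cn^2(D/r)^2\log(1/\epsilon)$ steps are needed. This proves the theorem when $\log H\le n^2\log(1/\epsilon)$.

Otherwise take the cone $p=\kappa x_1$ with $\kappa=8r/D$. Like the cylinder, it contains a ball of radius $r$ and has diameter at most $D$. Choose $\delta\leq D/2$ so that $q=\pi(x_1<\delta)=(n+1)/H$. Let $f=(1-x_1/\delta)_+$. Then $\E_\pi f=q/(n+1)$ and $\|f\|^2=2q/((n+1)(n+2))$. By reversibility and \eqref{eq:step},
\[
\cE(f)\le\E\big[\mathbf 1_{\{x_1<\delta\}}\min\{1,\Delta^2/\delta^2\}\big]\le Cq\kappa^2/n^2\le C\kappa^2\|f\|^2 .
\]
The start $h_0=Hf$ is an $H$-warm probability density with $\|h_0\|^2=2H/(n+2)$. By \eqref{eq:jensen}, reaching $\|h_t\|^2\le2$ takes at least $c\kappa^{-2}\log(H/(n+2))$ steps. In the present case this is at least $c(D/r)^2\log H$.
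\end{proof}

\subsection{Positive Ricci Curvature}

\begin{proof}[Proof of Theorem~\ref{thm:ricci}]
\emph{The metric.} Write points of $S^n\subset\mathbb C\times\R^{n-1}$ as $(b_1e^{i\vartheta},b_2,\dots,b_n)$, where $b\in S^{n-1}$ and $b_1\ge0$. The round metric is $g_B+b_1^2d\vartheta^2$, where $g_B$ is the round metric of this base hemisphere. Let $(b_1,b_2)=(p\cos u,p\sin u)$.

Fix a smooth non-decreasing function $\beta$ that is $0$ on $[0,\frac14]$ and $1$ on $[\frac12,\infty)$. Fix a smooth $\omega\ge0$, supported in $[-1,1]$, with $\omega(u)=1+u$ for $|u|\le\frac12$. For a small absolute constant $c_0$, put
\[
\zeta=\beta(p)\omega(u),\qquad \alpha=c_0\sqrt n,\qquad \varphi=b_1e^{\alpha\zeta},\qquad g=g_B+\varphi^2d\vartheta^2 .
\]
On the support of $\zeta$ we have $b_1\ge c$. So $g$ is round near $b_1=0$, and it is a smooth metric on $S^n$.

A function $F$ on $\R^n$ has spherical Hessian $\nabla^2F=\partial^2F-\ip b{\partial F}g_B$, where $\partial$ is the Euclidean derivative. Hence $\nabla^2b_1=-b_1g_B$. Since $\ip b{\partial\zeta}=p\beta'\omega\ge0$, also $\nabla^2\zeta\le C(db_1^2+db_2^2)$. It follows that
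\[
-C\alpha^2g_B\le\frac{\nabla^2\varphi}\varphi\le-g_B+C\alpha^2(db_1^2+db_2^2).
\]

By the warped product formulas, the Ricci tensor is $(n-2)g_B-\nabla^2\varphi/\varphi$ on the base directions and $-\Delta\varphi/\varphi$ on the unit fiber direction, with no mixed terms. Both are at least $n-1-2C\alpha^2$, which exceeds $n/2$ for small $c_0$. Every sectional curvature is a convex combination of $1$ and $-\nabla^2\varphi(X,X)/\varphi$, for some unit base vector $X$. Thus $|\Sec|\le Cn$.

Let $N_s$ be the cap of radius $s$ about $e_1$ in the base. On $N_{1/2}$ we have $\varphi=p\,k(u)$ with $k(u)=e^{\alpha(1+u)}\cos u$. For $\alpha\ge2$,
\[
k+k''=\alpha e^{\alpha(1+u)}(\alpha\cos u-2\sin u)\ge0 .
\]
So $p\,k(u)$ is $1$-homogeneous with non-negative Euclidean Hessian, which gives $\nabla^2\varphi\ge-\varphi g_B$. Hence $\Sec\le1$ over $N_{1/2}$. We also have $\varphi\ge1$ and $|\nabla\log\varphi|\le2\alpha$ there.

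\emph{The body.} Along any geodesic, $\varphi^2\dot\vartheta$ is constant, so $\vartheta$ is monotone. We claim that the injectivity radius is at least $1/4$ at points over $N_{1/4}$. Otherwise Klingenberg's lemma gives a conjugate point within distance $1/4$, or a geodesic loop of length less than $1/2$. Either would lie over $N_{1/2}$. The first is impossible because $\Sec\le1$ there. On the loop, $\vartheta$ is monotone and changes by less than $1/2$, so it is constant. The loop would then be a geodesic loop of the round base, and none is so short. This proves the claim.

Let $o$ be the point $b=e_1$, $\vartheta=0$. Put $R_0=1/20$ and
\[
\vartheta_0=e^{-\alpha(1+R_0/4)},\qquad K=\bar B(o,R_0)\cap\{|\vartheta|\le\vartheta_0\}.
\]
By Hessian comparison, $d(o,\cdot)^2/2$ has Hessian at least $g/2$ on $B(o,1/4)$. Two points of $K$ have a unique minimizing geodesic. It stays in $B(o,1/4)$, hence in $\bar B(o,R_0)$ by this convexity, and hence in $K$ by the monotonicity of $\vartheta$. The Hessian bound also shows that every geodesic in $K$ has length at most $\sqrt8R_0<1/4$, so it is minimizing. Thus $K$ is strongly convex, and $D\le1/10$.

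Let $x_0$ be the point $p=1$, $u=R_0/2$, $\vartheta=0$, and let $r=R_0/4=1/80$. The ball $\bar B(x_0,r)$ lies in $\bar B(o,R_0)$. On it $u\ge R_0/4$, so $\varphi\ge1/(2\vartheta_0)$ and $|\vartheta|\le2r\vartheta_0$. Hence $\bar B(x_0,r)\subseteq K$.

\emph{Most of $K$ is thin.} Put $u_1=R_0/8$ and $\tau=e^{-\alpha u_1}$. Call a point of $K$ \emph{thin} if $u\le u_1$. At such a point $\varphi\vartheta_0\le\tau$. Since $\varphi(e_1)\vartheta_0=\tau^2$,
\[
N_{R_0-\tau^2}\times[-\vartheta_0,\vartheta_0]\subseteq K\subseteq N_{R_0}\times[-\vartheta_0,\vartheta_0].
\]
If $b\in N_{R_0}$ and $u>u_1$, then $p\cos(u-u_1)\ge p\cos u/\cos u_1\ge\cos R_0/\cos u_1$. So these points lie in a cap whose radius is an absolute constant smaller than $R_0$. The volume of that cap is at most $e^{-cn}$ times that of $N_{R_0-\tau^2}$. The volume element is $\varphi\,d\Vol_B\,d\vartheta$, and $\varphi$ varies on $K$ by a factor at most $e^{C\alpha}$. Therefore the thin points have measure at least $1-e^{-cn}$.

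\emph{Steps are short.} Let $x$ be thin. Let $z$ be the fiber component of a uniform unit vector at $x$. With probability at least $1-C\sqrt{n\tau}$ we have $|z|\ge\sqrt\tau$. Along the geodesic, $\varphi^2\dot\vartheta=z\varphi(x)$, and $\varphi\le e^2\varphi(x)$ for times $|t|\le1/\alpha$. During that time
\[
|\dot\vartheta|\ge\frac{|z|}{e^4\varphi(x)}\ge\frac{\vartheta_0}{e^4\sqrt\tau}.
\]
So the geodesic leaves $K$ in both directions within time $2e^4\sqrt\tau$, which is less than $1/\alpha$ for large $n$. All chords have length at most $D$, so the mean chord length under $\pi$ is at most $e^{-c\sqrt n}$.

A geodesic of length less than $1/4$ with endpoints in $K$ is minimizing, and so lies in $K$. Hence hit-and-run and Algorithm~\ref{alg} move within the chord. So does the walk of \cite{GS}, except with probability $e^{-cn}$, since its proposal is the step size times a standard Gaussian vector. All three chains preserve $\pi$, and their mean step length at stationarity is at most $e^{-c\sqrt n}$.

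Take $A,A'$ from Lemma~\ref{lem:far}, and start uniformly on $A$. This start is $8$-warm. The expected distance travelled in $t$ steps is at most $8te^{-c\sqrt n}$, so $\mu_t(A')\le16nte^{-c\sqrt n}/D$. As $\pi(A')\ge1/2$ and $D\ge1/80$, the theorem follows.
\end{proof}

\section{From Uniform Sampling to Log-Concave Sampling and Optimization}\label{sec:opt}

Here $\Sec\ge0$, the body $K$ is strongly convex, and $f$ is convex and continuous. We normalize $\min f=0$; the algorithms do not depend on this normalization. For $\tau>0$ and an integer $m\ge2$, let $\nu_\tau$ be the distribution on $K$ with density proportional to $(\tau-f)_+^m$. We use the standard device of writing it as a marginal of a uniform distribution.

\begin{lemma}\label{lem:lift}
Suppose that $\tau-f\ge b>0$ on $\bar B(x_0,r)$ and that $\tau\le\Lambda b$. Then $\nu_\tau$ can be sampled to total variation error $\epsilon$ with
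\[
O\Big(\frac{(n+m)^2\Lambda^2D^2}{r^2}\log^2\frac{(n+m)\Lambda D}{r\epsilon}\Big)
\]
oracle calls in expectation.
\end{lemma}
\begin{proof}
The product $M\times\R^m$ has non-negative sectional curvature. In it, the body
\[
\{(x,y):x\in K,\ |y|\le r(\tau-f(x))/b\}
\]
is strongly convex, contains $\bar B((x_0,0),r)$, and has diameter at most $3\Lambda D$. Its uniform distribution has marginal $\nu_\tau$. Apply Theorem~\ref{thm:cold}.
\end{proof}

\begin{lemma}\label{lem:mean}
The law of $f$ under $\nu_\tau$ is stochastically increasing in $\tau$. Its mean $F(\tau)$ satisfies $F'(\tau)\le n/(n+m+1)$, and hence $F(\tau)\le n\tau/(n+m+1)$.
\end{lemma}
\begin{proof}
For $\tau<\tau'$, the ratio $d\nu_\tau/d\nu_{\tau'}$ is a non-increasing function of $f$. This gives the first claim.

Let $Z_k(\tau)=\int(\tau-f)_+^k\,d\pi$, so that $Z_k'=kZ_{k-1}$ and $F=\tau-Z_{m+1}/Z_m$. Apply Fact~\ref{f:BM} to the bodies $\{|y|\le\tau-f(x)\}$ in $M\times\R^{m+1}$. It shows that $Z_{m+1}^{1/(n+m+1)}$ is concave. Equivalently,
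\[
\frac{mZ_{m+1}Z_{m-1}}{Z_m^2}\le(m+1)\Big(1-\frac1{n+m+1}\Big).
\]
Thus $F'=-m+mZ_{m+1}Z_{m-1}/Z_m^2\le n/(n+m+1)$. Finally, $F(\tau)\to0$ as $\tau\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lc}]
We use a variant of slice sampling, and a contraction argument in the spirit of \cite{NRS}. Let $N=\lceil\log_2(12n/\epsilon)\rceil$ and $m=4n+\lceil C\log(N/\epsilon)\rceil$. Start at $X_0=x_0$. For $k=1,\dots,N$, draw $G_k\sim\mathrm{Gamma}(m+1)$, set $\tau_k=f(X_{k-1})+G_k$, and draw $X_k\sim\nu_{\tau_k}$.

This is the Gibbs sampler for the density proportional to $e^{-\tau}(\tau-f(x))_+^m$, whose $x$-marginal is the target. At stationarity, Lemma~\ref{lem:mean} gives $\E f\le\frac n{n+m+1}(\E f+m+1)$, that is, $\E f\le n$.

Couple the chain with a stationary copy $(X_k')$, using the same $G_k$ and the monotone coupling of the values of $f$. Initially $\E|f(X_0)-f(X_0')|\le2n$. By Lemma~\ref{lem:mean}, this quantity at least halves in each round. The Gamma density is unimodal and bounded by $1$, so shifting it by $s$ changes it by at most $|s|$ in total variation. Hence $\tau_N$, and with it $X_N$, is within $4n2^{-N}\le\epsilon/3$ of its stationary law.

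With probability at least $1-\epsilon/3$, all the $G_k$ lie in $[m/2,2m]$; otherwise we output $x_0$. On this event $\tau_k-f\ge m/4$ on $\bar B(x_0,r)$. Also $f(X_k)\le\tau_k$, so $\tau_k\le3Nm$. We can therefore implement each round by Lemma~\ref{lem:lift}, with $b=m/4$, $\Lambda=12N$ and error $\epsilon/(3N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:opt}]
Take $\tau=f(x_0)+2B$ and $m=\lceil12nB/\epsilon\rceil$. Lemma~\ref{lem:lift} applies with $b=B$ and $\Lambda=3$. By Lemma~\ref{lem:mean}, $F(\tau)\le3Bn/m\le\epsilon/4$. So Markov's inequality gives $\nu_\tau(f>\epsilon)\le1/4$. A sample with total variation error $1/4$ therefore has $f\le\epsilon$ with probability at least $1/2$. Return the best of $\lceil\log_2(1/\delta)\rceil$ independent samples.
\end{proof}

\end{document}
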